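# The Davis–Norman problem with any number of stocks: reflected optimal portfolios and smooth fit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study optimal consumption and investment with proportional transaction costs, power or logarithmic utility, and any number of correlated Black–Scholes stocks. We assume only that the value is finite. We prove that the optimal portfolio makes one initial trade and is continuous afterwards. It is the pathwise unique strong solution of a stochastic differential equation with oblique reflection in the no-trade region. We also prove that the value function is $C^2$ outside an explicit set contained in finitely many hyperplanes. Outside this set, second-order smooth fit holds on the whole free boundary, including corners of every codimension.

## 1. Model and results

### The model

Let $w$ be a $d$-dimensional Brownian motion on Wiener space, with its augmented filtration. The bank account is $S^0\equiv1$, and the stocks satisfy
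$$dS^i=S^i(\mu^i dt+\sigma^i\cdot dw),\qquad S^i_0=1,\qquad 1\le i\le d,$$
where $\sigma^1,\dots,\sigma^d$ are linearly independent. Define $\vartheta$ by $\sigma^i\cdot\vartheta=\mu^i$. Put $\mu^0=0$, $\sigma^0=0$ and $\sigma z=(\sigma^i\cdot z)_{0\le i\le d}$. The symbol $\circ$ denotes the componentwise product.

Stock $i$ is sold at $a_iS^i$ and bought at $b_iS^i$, where $0<a_i<b_i$. For a position $x=(x^0,\dots,x^d)$ and $I\subset\{1,\dots,d\}$, let
$$\ell_I(x)=x^0+\sum_{i\in I}\min(a_ix^i,b_ix^i),\qquad \ell=\ell_{\{1,\dots,d\}}.$$
The solvency cone and its dual are
$$K=\{\ell\ge0\},\qquad K^*=\{p:\ p^0\ge0,\ a_ip^0\le p^i\le b_ip^0\}.$$

A *strategy* from $x\in K$ consists of a consumption rate $c\ge0$ and an adapted càdlàg process $L$ with $L_{0-}=0$ and increments in $K$. The portfolio
$$dX=X\circ(\mu\,dt+\sigma\,dw)-dL-c\,e_0\,dt,\qquad X_{0-}=x,$$
is required to stay in $K$. The holdings $\varphi^i=X^i/S^i$ have finite variation.

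Fix $\gamma<1$. Let $U(c)=c^\gamma/\gamma$, or $U(c)=\log c$ if $\gamma=0$, and let $U^*(y)=\sup_c(U(c)-yc)$. The value function is
$$W(x)=\sup\mathbb E\int_0^\infty e^{-\beta t}U(c_t)\,dt.$$

**Standing assumption.** $W(e_0)$ is finite, and $\beta>0$ if $\gamma=0$.

An interest rate $r$ is included by discounting, which replaces $\mu^i$ by $\mu^i-r$ and $\beta$ by $\beta-\gamma r$.

The function $W$ is concave. Write $\partial W$ for its superdifferential and $W_i$ for its partial derivatives. The *no-trade region* is
$$\mathcal N=\{x\in\operatorname{int}K:\ \partial W(x)\cap\operatorname{int}K^*\ne\emptyset\}.$$
Where $W$ is differentiable, this is the usual condition $a_iW_0<W_i<b_iW_0$ for all $i$. Let $\overline{\mathcal N}$ be its closure in $\operatorname{int}K$. The selling face $\mathcal S_i$ consists of the $x\in\overline{\mathcal N}$ that have a supergradient with $p^i=a_ip^0$. The buying face $\mathcal B_i$ is defined by $p^i=b_ip^0$.

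The **reflected equation** asks for a continuous adapted process $X$ with values in $\overline{\mathcal N}$ such that:

- for $i\ge1$, $X^i=\varphi^iS^i$, where $\varphi^i$ has finite variation and Jordan decomposition $\varphi^i_0+\varphi^{i,+}-\varphi^{i,-}$;
- $\varphi^{i,-}$ increases only when $X\in\mathcal S_i$, and $\varphi^{i,+}$ only when $X\in\mathcal B_i$;
- $dX^0=-W_0(X)^{1/(\gamma-1)}dt+\sum_{i\ge1}S^i(a_i\,d\varphi^{i,-}-b_i\,d\varphi^{i,+})$.

### Results

**Theorem A (the optimal strategy).**

1. For each $x\in\operatorname{int}K$ there is exactly one $\pi(x)\in\overline{\mathcal N}$ with $x-\pi(x)\in K$ and $W(\pi(x))=W(x)$. The map $\pi$ is continuous.
2. Each $p\in K^*\setminus\{0\}$ is a supergradient at exactly one point $\Xi(p)\in\overline{\mathcal N}$. The map $\Xi$ is continuous and onto $\overline{\mathcal N}$. If $\overline{\mathcal N}$ avoids the hyperplanes $\{x^i=0\}$, $i\ge1$, then $\Xi$ is a homeomorphism, so the rays of $\overline{\mathcal N}$ form a topological $d$-cube.
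3. $W_0$ exists and is continuous on $\overline{\mathcal N}$. From each point of $\overline{\mathcal N}$, the reflected equation has a strong solution, and pathwise uniqueness holds.
4. From each $x\in\operatorname{int}K$ there is a unique optimal strategy. It trades to $\pi(x)$ at time zero and then follows the reflected equation.

Let
$$\Sigma=\bigcup_{i=1}^d\{x^i=0\}\ \cup\ \bigcup_I\{\ell_I=0\}.$$
This set does not meet the open positive orthant. For $d=1$, it meets $\operatorname{int}K$ only in the two coordinate axes.

**Theorem B (smooth fit).** $W\in C^2(\operatorname{int}K\setminus\Sigma)$. On this set it is a classical solution of
$$\max\Big\{\mathcal LW-\beta W+U^*(W_0),\ \max_i(a_iW_0-W_i),\ \max_i(W_i-b_iW_0)\Big\}=0,$$
where $\mathcal LW=\frac12\sum(\sigma^i\cdot\sigma^j)x^ix^jW_{ij}+\sum\mu^ix^iW_i$.

Some exceptional set is necessary. If $\mu=0$ and $\beta>0$, then (2.1) below and Jensen's inequality give $W(x)=W(\ell(x)e_0)$. This function has a kink on each $\{x^i=0\}$, $i\ge1$. At points of $\overline{\mathcal N}\cap\Sigma$, Proposition 8.1 still gives a second-order expansion in the stock prices.

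### Previous results

Magill and Constantinides [MC] predicted that the investor should trade just enough to stay in a no-trade region. For one stock this was proved by Davis and Norman [DN] and by Shreve and Soner [SS94]; see also [KM, CSZ]. Models with several stocks have been solved when they reduce to one dimension, as with independent stocks and exponential utility [L], or costs on a single asset [HTZ].

For general $d$, the value function was characterized as a viscosity solution in [AMS, KK]. De Vallière, Kabanov and Lépinette [DKL], the starting point of this paper, extended that theory to Lévy prices. They name the possible lack of smoothness as the obstacle to verification. Pham's survey [P] lists multidimensional regularity as open. Chen and Dai [CD] describe the shape of the trading regions for two stocks.

The strongest regularity result I know is due to Chen and Qian [CQ]. They treat the related long-run problem with exponential utility, assuming that the no-trade region lies in a compact subset of the open positive orthant. They prove $C^{2,\alpha}$ regularity where only one constraint binds, and at corners when $d=2$. They leave corners in higher dimensions open.

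In general singular control, Soner and Shreve [SS89] obtained $C^2$ regularity and a reflected optimal process for a two-dimensional problem. The higher-dimensional constructions of Kruk [Kr] and Dianetti and Ferrari [DF] use a modified Skorokhod problem that permits jumps along the boundary.

To my knowledge, Theorems A and B are new for every $d\ge2$. They cover arbitrary correlations and cost sizes, short positions and leverage. I do not prove a Hölder modulus for $D^2W$, and I do not treat the jumps or the general cones allowed in [DKL].

### Method and conventions

The main step is to prove that the set of positions requiring no immediate trade is closed. Following Bismut's idea [B], we replace a small change of the initial prices by a short burst of drift. A shadow price, in the sense of [CK, KM], has little volatility just after it comes close to the bid or the ask. If the burst is spread over many time scales, an investor therefore gains almost nothing by adapting her trades to it. This gives a uniform second-order estimate, Proposition 6.1, without any information on the free boundary.

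The letters $C$ and $\kappa$ denote large and small positive constants. They depend on the model and sometimes on a specified compact set. We write $f\asymp g$ if $\kappa g\le f\le Cg$. We freely use the mean value theorem for concave functions and the fact that $\partial W$ is locally bounded with closed graph.

## 2. Preliminaries

The function $W$ increases in the order defined by $K$. It satisfies $W(sx)=s^\gamma W(x)$, or $W(sx)=W(x)+\beta^{-1}\log s$ if $\gamma=0$. Since $W(\ell(x)e_0)\le W(x)\le W(C|x|e_0)$, it is finite and continuous on $\operatorname{int}K$.

Put $Y^*_t=\exp(-\vartheta\cdot w_t-|\vartheta|^2t/2)$. For $q\in K^*$,
$$Y^*_t\,q\cdot X_t+\int_{[0,t]}Y^*(q\cdot dL+q^0c\,ds)=q\cdot x+\int_0^tY^*\Big(\sum_iq^iX^i\sigma^i-(q\cdot X)\vartheta\Big)\cdot dw \tag{2.1}$$
is a nonnegative local martingale. If $x\in\partial K$, take $q\neq0$ with $q\cdot x=0$. Then $c=0$, so $W(x)=U(0)\in\{0,-\infty\}$.

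Taking $q\in\operatorname{int}K^*$ bounds the expectations of $Y^*_t|X_t|$ and $\int Y^*(|dL|+c\,ds)$ by $C|x|$. When $\gamma=0$, the inequality $\log c\le Y^*c-\log Y^*$ then shows that expected utility is well defined. Hölder's inequality bounds $\mathbb E|X_t|^s+\mathbb E\int_0^Tc^s\,dt$ for $0<s<1$ and $t\le T$. Hence the positive parts of
$$J_t=\int_0^te^{-\beta s}U(c_s)\,ds+e^{-\beta t}W(X_t)$$
are uniformly integrable over all strategies, for bounded $x$ and $t$.

We use the standard dynamic programming principle (see [KK, DKL]). It says that $J$ is a supermartingale and that, for bounded stopping times $\tau$,
$$\mathbb E\int_0^\infty e^{-\beta t}U(c_t)\,dt\le\mathbb EJ_\tau\le W(x). \tag{2.2}$$
The proof does not depend on the sign of $U$. The first inequality follows by conditioning on the path up to $\tau$. For the second, trade at $\tau$ to a nearby point of a countable dense subset of $\operatorname{int}K$ and follow a nearly optimal strategy from there. If $X_\tau\in\partial K$, liquidate instead. Applying the second inequality to shifted strategies gives the supermartingale property.

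Call a strategy *locally optimal* if $\mathbb EJ_t=W(x)$ for all $t$. Then $J$ is a martingale in a Brownian filtration, so $J$ and $W(X)$ are continuous. Optimal strategies are locally optimal.

**Lemma 2.1.** If $x_n\to x\in\partial K$, then $W(x_n)\to U(0)$. A locally optimal strategy exists from every $x\in\operatorname{int}K$.

*Proof.* Choose $1/n$-optimal strategies from $x_n$, and $q\in K^*\setminus\{0\}$ with $q\cdot x=0$. The local martingales (2.1) tend to zero uniformly in probability, and hence so do their quadratic variations. All $q^i$ are positive and the $\sigma^i$ are independent. Thus $\int_0^1c^n\,dt\to0$ in probability, and $X^n\to0$ in measure on $[0,1]\times\Omega$. So $J^n_t\to U(0)$ in measure. The first claim follows from (2.2) and uniform integrability.

For the second, take a maximizing sequence. We use Komlós' theorem and its version for increasing processes [Ka]: a sequence of increasing adapted processes, bounded in $L^1$ on each finite horizon, has forward convex combinations converging almost surely at all continuity times of an increasing limit. Apply this to $\int Y^*c^n\,dt$ and to $\int Y^*q\cdot dL^n$, with $q$ running through a basis contained in $K^*$. Arrange also that $c^n\to c$ almost everywhere.

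By Fatou's lemma, $\lim\int c^n\,dt-\int c\,dt$ is increasing. Add it to the cash component of the limit of $L^n$. This gives a strategy with $X^n_t\to X_t$ almost surely for all but countably many $t$. For these $t$, concavity and the reverse Fatou lemma give $\mathbb EJ_t\ge W(x)$. Since $J$ is a supermartingale, the strategy is locally optimal. ∎

Define $\Phi$ by $W(x)=W(\Phi(x)e_0)$. By Lemma 2.1, $\Phi$ is continuous on $K$, positive in the interior and zero on the boundary. It is homogeneous of degree one. Put $V=\gamma W$, or $V=1/\beta$ if $\gamma=0$. Then $V=V(e_0)\Phi^\gamma>0$.

Let $x,y\in\operatorname{int}K$ and $p\in\partial W(x)$. Monotonicity and scaling give $p\in K^*$ and
$$p\cdot x=V(x),\qquad W(y)\le W\Big(\frac{p\cdot y}{p\cdot x}\,x\Big),\qquad p^0\Phi(x)\ge V(x). \tag{2.3}$$
The last inequality is the case $y=e_0$ of the preceding one. For $x,y$ in a compact subset of $\operatorname{int}K$, it follows that
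$$W(y)\le W(x)+p\cdot(y-x)-\kappa\,\big(p\cdot(y-x)\big)^2. \tag{2.4}$$

We need two further facts.

- If also $p\in\partial W(y)$, then $W-V$ agrees at $x$ and $y$. Hence $W(x)=W(y)$ and $p\cdot(x-y)=0$.
- If $x-y\in K$ and $W(x)=W(y)$, then $\partial W(x)\subset\partial W(y)$, because $W(y+\delta)\le W(x+\delta)$.

Finally, with $R^i=p^i/p^0$, every vector $k$ satisfies
$$p\cdot k/p^0=\ell(k)+\sum_{i\ge1}\big[(R^i-a_i)(k^i)^++(b_i-R^i)(k^i)^-\big]. \tag{2.5}$$
So if $k\in K$ and $p\cdot k=0$, then $k=\sum_{i\ge1}k^i(e_i-R^ie_0)$. Here $R^i=a_i$ when $k^i>0$, $R^i=b_i$ when $k^i<0$, and each summand lies in $K$.

## 3. Dual processes

Fix a locally optimal strategy from $x\in\operatorname{int}K$. A *dual process* is a continuous adapted process $P$ such that $e^{-\beta t}S_t\circ P_t$ is a martingale and
$$P_t\in\partial W(X_t),\qquad P^0=U'(c)\ \text{a.e.},\qquad P\cdot dL=0.$$

For a second strategy $(L',c')$ from $x'$, put $\nu=X'-X$ and
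$$N_t=e^{-\beta t}P_t\cdot\nu_t,\qquad I_t=\int_0^te^{-\beta s}P^0(c'-c)\,ds,\qquad \Upsilon_t=\int_{[0,t]}e^{-\beta s}P\cdot dL'.$$
Integration by parts shows that $N+I+\Upsilon$ is a local martingale starting at $P_0\cdot(x'-x)$. The *duality gap* $\Delta=J-J'+N+I+\Upsilon$ is a sum of nonnegative terms:
$$\Delta_t=e^{-\beta t}\big[W(X_t)+P_t\cdot\nu_t-W(X'_t)\big]+\int_0^te^{-\beta s}\big[U(c)+U'(c)(c'-c)-U(c')\big]ds+\Upsilon_t. \tag{3.1}$$

Fix $q\in\operatorname{int}K^*$. For large $n$, let $\tau_n$ be the first time at which $\Phi(X_t)\le1/n$, or one of the continuous processes $t$, $|w_t|$ and $q\cdot(X_t+L_t)+\int_0^tc\,ds$ reaches $n$. On $[0,\tau_n]$, the portfolio stays in a compact subset of $\operatorname{int}K$.

**Lemma 3.1.** For each $p\in\partial W(x)$ there is a dual process on $[0,\tau_n]$ with $P_0=p$.

*Proof.* Write $\tau=\tau_n$. First, $c>0$ almost everywhere on $[0,\tau]$. This is clear for $\gamma\le0$. For $\gamma>0$, adding $\varepsilon1_{\{c=0\}}$ to consumption would otherwise gain order $\varepsilon^\gamma$ and lose only $O(\varepsilon)$, contradicting (2.2).

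Consider perturbations $(\delta,\tilde L-sL,fc)$ of $(x,L,c)$. Here $s\ge0$, $f$ is bounded and progressive, and $\tilde L$ is bounded and adapted with increments in $K$. These perturbations form a convex cone. The resulting change $\zeta$ of the portfolio is bounded on $[0,\tau]$, so small multiples are admissible up to $\tau$.

Differentiating the inequality $\mathbb EJ^\varepsilon_\tau\le W(x+\varepsilon\delta)\le W(x)+\varepsilon p\cdot\delta$ at $\varepsilon=0$ gives
$$\min_\Pi\ \mathbb E\Big[e^{-\beta\tau}\Pi\cdot\zeta_\tau+\int_0^\tau e^{-\beta t}U'(c)fc\,dt\Big]\le p\cdot\delta.$$
Here $\Pi$ ranges over the $\mathcal F_\tau$-measurable selections of $\partial W(X_\tau)$, a convex weakly compact subset of $L^2$. By the minimax theorem, one $\Pi$ works for all perturbations.

Define $P$ by $e^{-\beta t}S_t\circ P_t=\mathbb E[e^{-\beta\tau}S_\tau\circ\Pi\mid\mathcal F_t]$. The inequality becomes
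$$(p-P_0)\cdot\delta+\mathbb E\int_{[0,\tau]}e^{-\beta t}P\cdot d(\tilde L-sL)+\mathbb E\int_0^\tau e^{-\beta t}\big(P^0-U'(c)\big)fc\,dt\ge0.$$
Hence $P_0=p$, $P\in K^*$, $P\cdot dL=0$ and $P^0=U'(c)$.

It remains to show that $P_t\in\partial W(X_t)$ for $t<\tau$. Start a locally optimal strategy $X'$ from $y\in\operatorname{int}K$ at time $t$, and form the gap on $[t,\tau]$. It is a true martingale plus the nonnegative local martingale
$$e^{-\beta u}P_u\cdot X'_u+\int_{[t,u]}e^{-\beta s}(P^0c'\,ds+P\cdot dL'),$$
so it is a supermartingale. It is nonnegative at $\tau$. Therefore $W(X_t)+P_t\cdot(y-X_t)-W(y)\ge0$. Take rational $t$ and $y$ and use right-continuity. ∎

For the rest of this section we work on $[0,\tau_n]$. Let $H^i\cdot dw$ be the martingale part of $dP^i$, and define
$$G(x,p)=\sum_ix^ip^i\sigma^i,\qquad \mathcal E(x,p)=G(x,p)\cdot\vartheta+U^*(p^0)-\beta W(x),$$
$$G_t=G(X_t,P_t),\qquad\mathcal E_t=\mathcal E(X_t,P_t),\qquad\Gamma_t=\sum_iX^i_t\,\sigma^i(H^i_t)^\top.$$
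Summing the supergradient inequality over partitions shows that
$$W(X)-\int P\cdot dX\quad\text{is nonincreasing.} \tag{3.2}$$
This identifies the martingale part of $W(X)$. Since $J$ is a martingale,
$$dW(X)=\big(\beta W(X)-U(c)\big)dt+G\cdot dw=P\cdot dX-\mathcal E\,dt. \tag{3.3}$$

Let $M$ be the set of points of $\operatorname{int}K$ from which some locally optimal strategy makes no initial trade. By conditioning, $X_t\in M$ almost surely on $\{t<\tau_n\}$, for each fixed $t$.

The right-continuous processes $P^0$ and $G$ are determined by the strategy, through $P^0=U'(c)$ and (3.3). So for $x\in M$, the numbers $p^0$ and $x^ip^i$ do not depend on the choice of $p\in\partial W(x)$. In other words,
$$\text{at }x\in M,\ W_0\text{ exists, and }W_i\text{ exists whenever }x^i\ne0. \tag{3.4}$$
On $M$ we may therefore write $G(x)$ and $\mathcal E(x)$. These functions and $W_0$ are continuous on $M$.

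**Lemma 3.2.** For almost every $(t,\omega)$, the matrix $\Gamma_t$ is symmetric and
$$\tfrac12\operatorname{tr}\Gamma_t=-\mathcal E_t,\qquad z\cdot\Gamma_tz\le-(1-\gamma)\frac{(G_t\cdot z)^2}{V(X_t)}\quad(z\in\mathbb R^d).$$

*Proof.* For almost every fixed $t$, the following hold almost surely on $\{t<\tau_n\}$:

- $t$ is an $L^2$ Lebesgue point of $H$;
- the variation of $L$ on $[t,t+\varepsilon]$ is $O(\varepsilon)$;
- $\varphi^i_{t+\varepsilon}=o(\varepsilon)$ whenever $\varphi^i_t=0$.

Fix such a $t$. Put $\tilde w_u=(w_{t+\varepsilon u}-w_t)/\sqrt\varepsilon$ and
$$g_\varepsilon(z)=\varepsilon^{-1}\big[W(X_t+\sqrt\varepsilon\,X_t\circ\sigma z)-W(X_t)-\sqrt\varepsilon\,G_t\cdot z\big].$$
By (3.3), with errors in probability,
$$\begin{aligned}W(X_{t+\varepsilon})-W(X_t)-P_t\cdot(X_{t+\varepsilon}-X_t)&=\int_t^{t+\varepsilon}(P_s-P_t)\cdot dX_s-\int_t^{t+\varepsilon}\mathcal E_s\,ds\\&=\varepsilon\Big(\int_0^1(\Gamma_t\tilde w)\cdot d\tilde w-\mathcal E_t\Big)+o(\varepsilon).\end{aligned}$$

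Let $y=X_t+\sqrt\varepsilon\,X_t\circ\sigma\tilde w_1$. Then $X_{t+\varepsilon}-y=O(\varepsilon)$, and its $i$th coordinate is $o(\varepsilon)$ if $i\ge1$ and $X^i_t=0$. By (3.4) and the mean value theorem, replacing $X_{t+\varepsilon}$ by $y$ on the left changes it by $o(\varepsilon)$. Thus
$$g_\varepsilon(\tilde w_1)-\int_0^1(\Gamma_t\tilde w)\cdot d\tilde w+\mathcal E_t\to0\quad\text{in probability.}$$

Since $\tilde w$ is independent of $\mathcal F_t$, we may replace it by one fixed independent Brownian motion. Pass to an almost surely convergent subsequence. Given $\mathcal F_t$, the stochastic integral is then a function of $\tilde w_1$ alone. The antisymmetric part of $\Gamma_t$ contributes a Lévy area, which changes sign under $\tilde w_u\mapsto\tilde w_1-\tilde w_{1-u}$. This map preserves the law and the endpoint, so the antisymmetric part vanishes.

It follows that $g_\varepsilon(z)\to\frac12(z\cdot\Gamma_tz-\operatorname{tr}\Gamma_t)-\mathcal E_t$ for almost every $z$, and by concavity for every $z$. Taking $z=0$ gives the identity. Bounding $g_\varepsilon$ by (2.3) gives the inequality. ∎

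## 4. Global bounds and uniqueness

**Lemma 4.1.** Every locally optimal strategy from $x\in\operatorname{int}K$ is optimal. For each $p\in\partial W(x)$ it has a dual process on $[0,\infty)$ with $P_0=p$. With constants depending only on the model,
$$|X|\asymp c\asymp\Phi(X),\qquad|P|\asymp P^0\asymp\Phi(X)^{\gamma-1},\qquad|G|+|\Gamma|\le CV(X). \tag{4.1}$$
The process $\log\Phi(X)$ has bounded drift and volatility.

*Proof.* The ratio $(U^*(p^0)-\beta W(x))/V(x)$ is invariant under scaling. It is bounded above, because $U^*$ decreases and $p^0\ge V(e_0)$ when $\Phi(x)=1$. Lemma 3.2 gives
$$\frac{1-\gamma}{2V}|G|^2\le-\tfrac12\operatorname{tr}\Gamma=\mathcal E\le|\vartheta||G|+CV.$$
As $\Gamma$ is negative semidefinite, $|G|+|\Gamma|\le CV$. Together with $P\cdot X=V$, this gives $P^0|X|\le CV$. Now (2.3) and $\Phi(x)\le C|x|$ yield (4.1) before $\tau_n$.

By (3.3), $\log\Phi(X)$ has bounded coefficients. Hence $\tau_n\to\infty$, and the suprema of $\Phi(X)$ and $1/\Phi(X)$ over bounded intervals have moments of all orders.

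If $\gamma\ne0$, then $dV(X)=(\beta V-c^\gamma)dt+\gamma G\cdot dw$ and $c^\gamma\ge\kappa V$. So $\mathbb Ee^{-\beta t}V(X_t)\le e^{-\kappa t}V(x)$. If $\gamma=0$, then $\mathbb E|W(X_t)|$ grows at most linearly. In both cases
$$\mathbb E\Big[e^{-\beta T}|W(X_T)|+\int_T^\infty e^{-\beta t}|U(c)|\,dt\Big]\to0\qquad(T\to\infty), \tag{4.2}$$
locally uniformly in $x$. This proves optimality.

The stopped martingales from Lemma 3.1 are bounded in $L^2$ on each finite horizon. Suitable forward convex combinations converge locally uniformly, almost surely and in $L^2$. The conditions defining a dual process are closed and convex, so they hold for the limit. ∎

From now on $c$ denotes the continuous version $(P^0)^{1/(\gamma-1)}$.

**Lemma 4.2.** Let $X$ be optimal from $x$, and suppose that $\partial W(x)\cap\partial W(x')\ne\emptyset$. Let $X'$ be a portfolio from $x'$ that stays in $\operatorname{int}K$ and for which $J'$ is a local martingale starting at $W(x')$. It may be adapted to any filtration in which $w$ is a Brownian motion. Then $X'_t=X_t$ for all $t\ge0$, and $c'=c$.

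*Proof.* Start $P$ at a common supergradient. The gap (3.1) is a nonnegative local martingale starting at zero, so it vanishes. Thus $c'=c$ and $P_t\in\partial W(X'_t)$. Consequently $W(X')=W(X)$ and $P\cdot\nu=0$.

Apply (3.2) to both portfolios. It shows that $\int P\cdot d\nu$ has finite variation, so $\sum_iP^i\nu^i\sigma^i=0$ almost everywhere. Hence $\nu^i=0$ for $i\ge1$, and then $\nu^0=0$. ∎

So the optimal portfolio $X^x$ is unique. Define $\pi(x)=X^x_0$. Then
$$M=\{x:\pi(x)=x\},\qquad\pi(x)\in M,\qquad x-\pi(x)\in K,\qquad W(\pi(x))=W(x).$$
Moreover $|x|\asymp\Phi(x)$ on $M$, and
$$\text{distinct points of }M\text{ have no common supergradient.} \tag{4.3}$$
In particular, $\pi(x)$ is the only $y\in M$ with $x-y\in K$ and $W(y)=W(x)$.

## 5. Three estimates

Put $R^i=P^i/P^0\in[a_i,b_i]$, so that $R^iS^i$ is the shadow price. Define $\lambda$ and $\rho^i$ by
$$H^0=-P^0\lambda,\qquad H^i=P^0\rho^i-P^i\lambda.$$
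With $\alpha^i=R^i(\mu^i-\sigma^i\cdot\lambda)$, Itô's formula gives
$$dR^i=-\alpha^i\,dt+\rho^i\cdot\big(dw-(\sigma^i-\lambda)dt\big). \tag{5.1}$$

**Lemma 5.1 (cash perturbations).** For $x\in M$ and $|u|\le\kappa\Phi(x)$,
$$W(x+ue_0)\ge W(x)+W_0(x)u-C\Phi(x)^{\gamma-2}u^2. \tag{5.2}$$
Every dual process satisfies $|\lambda|\le C$, $|X^i\rho^i|\le C\Phi(X)$ and $\mathbb E\int_0^1|\rho^i|^2dt\le C$.

*Proof.* By scaling, assume $\Phi(x)=1$. Let $\tau=1\wedge\inf\{t:\Phi(X_t)\le C_1|u|\}$. From $x+ue_0$, use the trades $L$ and the consumption $c+u$ until $\tau$. The portfolio is $X_t+(1-t)ue_0$. If $C_1$ is large, then $c+u\ge c/2$, and the portfolio divided by $\Phi(X_t)$ stays in a fixed compact subset of $\operatorname{int}K$. By (2.2) and (4.1),
$$W(x+ue_0)-W(x)\ge u\,\mathbb E\Big[\int_0^\tau e^{-\beta t}P^0_t\,dt+(1-\tau)e^{-\beta\tau}P^0_\tau\Big]-Cu^2-C|u|^\gamma\,\mathbb P(\tau<1).$$
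The expectation equals $P^0_0$, since $e^{-\beta t}P^0_t$ is a martingale. The negative moments of $\Phi(X)$ give $\mathbb P(\tau<1)\le C|u|^{2-\gamma}$. This proves (5.2).

Let $x,x'\in M$ have supergradients $p,p'$, with $\Phi(x')/\Phi(x)\in[1/2,2]$. Combining (5.2) with the supergradient inequalities gives
$$(p^0-p'^0)u-C\Phi(x)^{\gamma-2}u^2\le-(p'-p)\cdot(x'-x).$$
Take $u$ to be a small multiple of $\Phi(x)^{2-\gamma}(p^0-p'^0)$. Then
$$(p'^0-p^0)^2\le-C\Phi(x)^{\gamma-2}(p'-p)\cdot(x'-x).$$
Summing along partitions of an optimal path gives $|H^0|^2\le-C\Phi(X)^{\gamma-2}\operatorname{tr}\Gamma$. So $\lambda$ is bounded, by (4.1).

The bound on $\Gamma$ gives $|X^iH^i|\le CV(X)$, and hence the bound on $X^i\rho^i$. The last bound follows from Itô's formula for the bounded process $(R^i)^2$. ∎

Let $\mathbb P^i$ be the measure on $\mathcal F_1$ under which $w-\int(\sigma^i-\lambda)dt$ is a Brownian motion. Under $\mathbb P^i$, the process $R^i+\int\alpha^i\,dt$ is a bounded martingale. Since $\lambda$ is bounded, the total variation distance between $\mathbb P^i$ and $\mathbb P$ on $\mathcal F_T$ is at most $C\sqrt T$.

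**Lemma 5.2 (stability).** The processes $\lambda$, $G$ and $\mathcal E$ depend continuously on $x\in\operatorname{int}K$, as elements of $L^2([0,1]\times\Omega)$.

*Proof.* Averaging the optimal strategies from $x$ and $y$ gives
$$\mathbb E\int_0^\infty e^{-\beta t}\Big[U\Big(\frac{c^x+c^y}2\Big)-\frac{U(c^x)+U(c^y)}2\Big]dt\le W\Big(\frac{x+y}2\Big)-\frac{W(x)+W(y)}2.$$
So $c^y\to c^x$ in measure on bounded intervals as $y\to x$. By the moment bounds and (4.2), the martingales
$$e^{-\beta t}U'(c^y_t)\qquad\text{and}\qquad J^y_t=\mathbb E\Big[\int_0^\infty e^{-\beta s}U(c^y_s)\,ds\ \Big|\ \mathcal F_t\Big]$$
converge in $L^2$ on $[0,1]$. So do their integrands, $-e^{-\beta t}P^0\lambda$ and $e^{-\beta t}G$. Thus $P^0$, $W(X)$, $\lambda$ and $G$ converge in measure, and the moment bounds finish the proof. ∎

For $h\in\mathbb R^d$, let $x^h=x\circ e^{\sigma h}$ be the position $x$ after a change of stock prices. For $p\in\partial W(x)$ and small $h$, put
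$$B_{x,p}(h)=W(x)+p\cdot(x^h-x)-W(x^h)\ \ge0.$$
For $x\in M$ this does not depend on $p$, and we write $B_x$. Note that $S_t\circ x=x^{z_t}$, where $z_t$ is $w_t$ plus a constant drift.

**Lemma 5.3 (postponing trades).** Let $x_m\to x$, with all these points in $M$, and let $t_m\downarrow0$. Suppose that $X^{x_m}_{s_m}\to x$ in probability whenever $0\le s_m\le t_m$. Then, for small fixed $r>0$,
$$\limsup_m\ t_m^{-1}\,\mathbb E\big[B_{x_m}(z_{t_m});\ |z_{t_m}|\le r\big]\le\mathcal E(x).$$
By right-continuity, the hypothesis holds when $x_m\equiv x$.

*Proof.* We drop the index $m$. Put
$$k^i_s=-\int_0^sR^i\,d\varphi^i=R^i_0\varphi^i_0-R^i_s\varphi^i_s+\int_0^s\varphi^i\,dR^i.$$
Since $R^i\varphi^i=X^iP^i/(P^0S^i)$, the hypothesis, (3.4) and Lemma 5.1 show that $k^i_s\to0$ in every $L^j$, uniformly for $s\le t$. Therefore
$$\xi=\sum_{i\ge1}\int_0^t(S^i_t/S^i_s-1)R^i_s\,dL^i_s=\sum_{i\ge1}\int_0^tk^i_{s-}\,dS^i_s$$
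satisfies $\mathbb E\xi=o(t)$ and $\|\xi\|_4=o(\sqrt t)$.

Let $u=\int_0^tc\,ds+\xi$. By (2.5),
$$S_t\circ x-X_t-ue_0=\sum_{i\ge1}\int_0^t\frac{S^i_t}{S^i_s}(e_i-R^i_se_0)\,dL^i_s\ \in K.$$
Outside an event whose probability is smaller than every power of $t$, we have $|z_t|\le r$ and $|u|\le\kappa\Phi(X_t)$. Then (5.2) gives
$$W(S_t\circ x)\ge W(X_t)+P^0_tu-C\Phi(X_t)^{\gamma-2}u^2.$$
The last term has expectation $o(t)$. Since $\|P^0_t-p^0\|_2=O(\sqrt t)$, we have $\mathbb EP^0_tu=tp^0c_0+o(t)$. Also
$$\mathbb EW(X_t)=W(x)+t\big(\beta W(x)-U(c_0)\big)+o(t),\qquad\mathbb E\,p\cdot(S_t\circ x-x)=t\,G(x)\cdot\vartheta+o(t).$$
Substitute these in the definition of $B_x$ and use $U(c_0)-p^0c_0=U^*(p^0)$. ∎

## 6. The main estimate

**Proposition 6.1.** Let $\mathcal C\subset\operatorname{int}K$ be compact. There are $\kappa>0$, numbers $r_n>0$ and $\varepsilon_n\to0$, and distribution functions $\psi_n$ with the following properties. Each $\psi_n$ is an average of uniform distributions on intervals $[0,t_j]\subset[0,n^{-2}]$. For large $n$ and all $x\in\mathcal C$, $p\in\partial W(x)$ and $|h|\le r_n$,
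$$B_{x,p}(h)\ \ge\ q_n(h)+\kappa\Big(\Big(G(x,p)-\mathbb E\int G_t\,d\psi_n\Big)\cdot h\Big)^2-\varepsilon_n|h|^2. \tag{6.1}$$
Here the processes belong to $X^x$ and a dual process starting at $p$, and
$$q_n(h)=\mathbb E\int\Big[-(1-\psi_n(t))\,h\cdot\Gamma_th+(\lambda_t\cdot h)(\hat G_t\cdot h)\Big]d\psi_n(t),$$
$$\hat G_t=G(x,p)-(1-\psi_n(t))G_t-\int_0^tG_s\,d\psi_n(s).$$

*Proof.* In this proof, $o(1)$ denotes a quantity that tends to zero, uniformly in $x$ and $p$, when first $h\to0$ and then $n\to\infty$. Constants $C_n$ may depend on $n$, while $C$ and $\kappa$ do not. Thus $C_n|h|=o(1)$.

**Step 1: the time scales.** We choose $T=t_1=n^{-2}$ and $t_{j+1}\le t_j/2$, and define $\psi=\psi_n$ by
$$\psi'=\frac1n\sum_{j=1}^nt_j^{-1}1_{[0,t_j]}.$$
We claim that the $t_j$ can be chosen so that, for all $x\in\mathcal C$,
$$\int t\,\psi'(t)^2dt\le\frac Cn,\qquad\operatorname{Var}\Big(\int\lambda\,d\psi\Big)\le\frac Cn. \tag{6.2}$$
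The first integral is at most $n^{-2}\sum_{j,l}2^{-|j-l|}$.

For the variance, suppose that $t_j$ has been chosen. By Lemma 5.2, the variables $\bar\lambda_j=t_j^{-1}\int_0^{t_j}\lambda\,dt$, for $x\in\mathcal C$, form a compact subset of $L^2$. By Blumenthal's law, $\mathbb E[\,\cdot\mid\mathcal F_s]\to\mathbb E$ as $s\downarrow0$, uniformly on compact subsets of $L^2$. Choose $t_{j+1}$ so that
$$\big\|\mathbb E[\bar\lambda_j\mid\mathcal F_{t_{j+1}}]-\mathbb E\bar\lambda_j\big\|_2\le1/n\qquad(x\in\mathcal C).$$
The $\bar\lambda_j$ are bounded, and distinct ones now have covariance $O(1/n)$. This proves (6.2).

**Step 2: shadow volatility near the bid and the ask.** Let
$$\tau^i=\inf\{t:\ R^i_t\notin(a_i+t_n,\ b_i-t_n)\}.$$
Put $\chi_t=1$ if $|\rho^i_t|^2\le\sqrt n\,t$ for every $i$ with $\tau^i\le t$, and $\chi_t=0$ otherwise. We claim that
$$\mathbb E\int(1-\chi)\,d\psi=o(1). \tag{6.3}$$

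Fix $s=t_j$. Under $\mathbb P^i$, consider the martingale $R^i_t-R^i_{\tau^i}+\int_{\tau^i}^t\alpha^i\,du$ on $[\tau^i,s]$. It is at least $-Cs$ if $R^i_{\tau^i}$ is near $a_i$, and at most $Cs$ if $R^i_{\tau^i}$ is near $b_i$. A Brownian motion stays above $-a$ until time $b$ with probability at most $a/\sqrt b$. A time change therefore gives
$$\mathbb P^i\Big(\int_{\tau^i\wedge s}^s|\rho^i|^2dt>n^{1/4}s^2\Big)\le Cn^{-1/8}.$$
Off this event, the set $\{t\in[\tau^i,s]:|\rho^i_t|^2>\sqrt n\,t\}$ has length at most $2n^{-1/8}s$. To see this, discard $[0,n^{-1/8}s]$ and apply Chebyshev's inequality on the rest. Return to $\mathbb P$, sum over $i$ and average over $j$ to get (6.3).

**Step 3: the coupling.** Put
$$\theta_t=h\chi_t\psi'(t),\qquad\Psi_t=\int_0^t\chi\,d\psi,\qquad w'=w-\int\theta\,dt.$$
Let $\mathbb Q$ be the Girsanov measure under which $w'$ is a Brownian motion. Its total variation distance from $\mathbb P$ is at most $C_n|h|$.

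Let $(X',L',c')$ be the optimal strategy from $x^h$, evaluated on the path $w'$. Then $J'$ is a $\mathbb Q$-martingale. Write
$$X'^i=\varphi'^iS'^i,\qquad S'^i_t=S^i_t\,e^{(1-\Psi_t)\sigma^i\cdot h}.$$
The $S'^i$ are the prices driven by $w'$ and started at $e^{\sigma^i\cdot h}$. So $\varphi'^i$ changes only by trading, and $\varphi'^i_{0-}=\varphi^i_{0-}=x^i$.

Let $\tau$ be the minimum of $T$ and the first time at which one of the following happens:

- $\Phi(X)$ or $\Phi(X')$ leaves $(\Phi(x)/2,\,2\Phi(x))$;
- $|w|$ reaches $1$;
- $\int_0^t\sum_i|\rho^i|^2ds$ reaches $n$.

By Lemmas 4.1 and 5.1, $\mathbb Q(\tau<T)=o(1)$. Stop all processes at $\tau$. The two portfolios then stay in a fixed compact subset of $\operatorname{int}K$. The processes $c$, $c'$, $S^i$, $S'^i$ and $Y_t=e^{-\beta t}P^0_t$ are bounded above and away from zero.

Use the notation $\nu,N,I,\Upsilon,\Delta$ of Section 3. Integration by parts now gives
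$$N=N^\circ+m+D-I-\Upsilon, \tag{6.4}$$
where
$$N^\circ_t=p\cdot(x^h-x)-\int_0^te^{-\beta s}G\cdot\theta\,ds,\qquad D_t=\int_0^t\Big(Y\sum_{i\ge1}\nu^i\rho^i-N\lambda\Big)\cdot\theta\,ds,$$
$$m_t=\int_0^tv\cdot dw',\qquad v=Y\sum_{i\ge1}\nu^i(R^i\sigma^i+\rho^i)-N\lambda.$$
Since $dJ=e^{-\beta t}G\cdot(dw'+\theta\,dt)$, the process $\Delta-D$ is a $\mathbb Q$-martingale starting at $B_{x,p}(h)$. From (3.1) and (2.4),
$$B_{x,p}(h)+\mathbb E^{\mathbb Q}D_\tau\ge\kappa\Lambda,\qquad\Lambda:=\mathbb E^{\mathbb Q}\Big[N_\tau^2+\int_0^\tau(c'-c)^2dt+\Upsilon_\tau\Big]. \tag{6.5}$$

Write $\|D\|$ and $\|I\|$ for total variations on $[0,\tau]$. Let $N^*$ be the supremum of $|N|$, including its value $N^\circ_0$ before the initial trade. Then
$$N^*\le C,\qquad\|D\|\le C_n|h|,\qquad\mathbb E^{\mathbb Q}\|I\|^2\le CT\Lambda.$$
In particular, (6.5) gives $\Lambda\le C_n|h|$. Define the finite quantity
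$$\Theta^2=|h|^2+\Lambda+\mathbb E^{\mathbb Q}\big[\langle m\rangle_\tau+(N^*)^2\big].$$

**Step 4: changing the trades gains almost nothing.** For $i\ge1$, write
$$\nu^i=X^i\big(e^{(1-\Psi)\sigma^i\cdot h}-1\big)+\eta^i,\qquad\eta^i=(\varphi'^i-\varphi^i)S'^i. \tag{6.6}$$
We claim that
$$\mathbb E^{\mathbb Q}\int_0^\tau\sum_i|\eta^i||\rho^i||\theta|\,dt=o(1)\,\Theta^2. \tag{6.7}$$

Before $\tau^i$, the portfolio $X$ does not trade stock $i$. By (2.5), each unit of this stock traded by $X'$ before $\tau^i$ adds at least $\kappa t_n$ to $\Upsilon$. Hence
$$\zeta_t:=\sum_{i:\,t<\tau^i}|\eta^i_t||\rho^i_t|\le C_n\Upsilon_\tau\sum_i|\rho^i_t|.$$

Since $X^i\rho^i$ and $\lambda$ are bounded, the definition of $v$ gives
$$\Big|\sum_i\eta^i(R^i\sigma^i+\rho^i)\Big|\le C(|v|+|N|+|h|).$$
On $\{\chi_t=1\}$, the stocks with $\tau^i\le t$ satisfy $|\rho^i_t|\le n^{1/4}\sqrt t\le n^{-3/4}$. The vectors $R^i\sigma^i$ are uniformly independent. For large $n$, it follows that $|\eta|\le C(|v|+|N|+|h|+\zeta)$ on this set. Therefore
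$$\chi\sum_i|\eta^i||\rho^i|\le Cn^{1/4}\sqrt t\,(|v|+|N|+|h|)+C\zeta.$$
Multiply by $|h|\psi'$ and integrate. By Cauchy–Schwarz, (6.2) and the definition of $\tau$, the result is at most
$$Cn^{-1/4}|h|\big(\langle m\rangle_\tau+(N^*)^2+|h|^2\big)^{1/2}+C_n|h|\Upsilon_\tau.$$
This proves (6.7).

**Step 5: bounding $\Theta$.** By (6.6) and (6.7), $\mathbb E^{\mathbb Q}\|D\|\le C\Theta^2$. Since $\|D\|\le C_n|h|$, also $\mathbb E^{\mathbb Q}\|D\|^2=o(1)\Theta^2$.

Itô's formula for $N^2$, together with $N^*\le C$, gives
$$\mathbb E^{\mathbb Q}\langle m\rangle_\tau\le C\Lambda+C\,\mathbb E^{\mathbb Q}\big[N^*(|h|+\|D\|+\|I\|)\big].$$
Equation (6.4), Doob's inequality and the bound $\min(C,\Upsilon_\tau)^2\le C\Upsilon_\tau$ give
$$\mathbb E^{\mathbb Q}(N^*)^2\le C\big(|h|^2+\Lambda+\mathbb E^{\mathbb Q}\|D\|^2+\mathbb E^{\mathbb Q}\langle m\rangle_\tau\big).$$
Combine these by Young's inequality and absorb the term $o(1)\Theta^2$. We obtain
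$$\Theta^2\le C(|h|^2+\Lambda). \tag{6.8}$$
In particular $\Theta=o(1)$, and
$$\mathbb E^{\mathbb Q}\big[\|D\|+\|I\|+\Upsilon_\tau\big]\le C\Theta^2+C\sqrt T\,\Theta=o(1)\,\Theta. \tag{6.9}$$

**Step 6: evaluating $D_\tau$.** Substitute (6.6) and (6.4) in the definition of $D$. By (6.7) and (6.9), the terms containing $\eta$ and $D-I-\Upsilon$ have expectation $o(1)\Theta^2$. Since $m$ is a martingale of mean zero, the term containing it satisfies
$$\mathbb E^{\mathbb Q}\int_0^\tau m_t\,\lambda_t\cdot\theta_t\,dt=\mathbb E^{\mathbb Q}\Big[m_\tau\Big(\int_0^\tau\lambda\chi\,d\psi-\mathbb E\int\lambda\,d\psi\Big)\cdot h\Big].$$
The vector in parentheses is bounded, and it tends to zero in probability by (6.2) and (6.3). So this term is also $o(1)\Theta^2$.

The remaining terms are bounded by $C|h|^2$. With an error $o(1)|h|^2$, we may linearize the exponentials in them and replace $\mathbb Q,\tau,\chi,\Psi,e^{-\beta t}$ by $\mathbb P,T,1,\psi,1$. This leaves
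$$\mathbb E\int\Big[(1-\psi)P^0\sum_{i\ge1}X^i(\sigma^i\cdot h)(\rho^i\cdot h)-(\lambda\cdot h)\Big(G(x,p)-\int_0^tG\,d\psi\Big)\cdot h\Big]d\psi(t).$$
Since $P^0\sum X^i(\sigma^i\cdot h)(\rho^i\cdot h)=h\cdot\Gamma h+(G\cdot h)(\lambda\cdot h)$, this equals $-q_n(h)$. Now (6.5) and (6.8) give
$$B_{x,p}(h)\ge q_n(h)+\tfrac\kappa2\Lambda-o(1)|h|^2.$$

Finally, (6.4) and (6.9) give
$$\mathbb E^{\mathbb Q}N_\tau=\Big(G(x,p)-\mathbb E\int G\,d\psi\Big)\cdot h+o(1)\,\Theta.$$
As $(\mathbb E^{\mathbb Q}N_\tau)^2\le\Lambda$, the square in (6.1) is at most $3\Lambda+o(1)|h|^2$. This proves (6.1). ∎

## 7. The optimal portfolio does not jump

**Proposition 7.1.** $M$ is closed in $\operatorname{int}K$.

*Proof.* Let $x_m\in M$ converge to $x\in\operatorname{int}K$. Along a subsequence, $p_m\in\partial W(x_m)$ converges to some $p\in\partial W(x)$. Apply Proposition 6.1 to a compact set containing all these points.

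For fixed $m$ and $n$, put $h=z_t$ in (6.1). Take expectations on $\{|z_t|\le r\}$ for a small $r$, divide by $t$ and let $t\downarrow0$. Lemma 5.3 for a constant sequence, together with Lemma 3.2, gives
$$\mathcal E(x_m,p_m)\ge\mathbb E\int\big[2(1-\psi_n)\mathcal E_t+\lambda_t\cdot\hat G_t\big]d\psi_n+\kappa\Big|G(x_m,p_m)-\mathbb E\int G_t\,d\psi_n\Big|^2-d\varepsilon_n,$$
where the processes start from $x_m$. Let $m\to\infty$. By Lemma 5.2, the same inequality holds for $(x,p)$ and the processes started from $x$.

Put $k=x-\pi(x)$ and $g=G(x,p)-G_0=\sum_ik^ip^i\sigma^i$. Then $\mathcal E(x,p)=\mathcal E_0+g\cdot\vartheta$. Now let $n\to\infty$, using right-continuity at time zero and $\int2(1-\psi_n)\,d\psi_n=1$. We get
$$\kappa|g|^2\le\mathbb E\int g\cdot(\vartheta-\lambda)\,d\psi_n+o(1)=p^0\sum_{i\ge1}k^i\,\mathbb E^{\mathbb P^i}\!\int\alpha^i\,d\psi_n+o(1).$$

If $k^i>0$, then $R^i_0=a_i$ by (2.5). Hence, for every $s\le1$,
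$$\mathbb E^{\mathbb P^i}\int_0^s\alpha^i\,dt=a_i-\mathbb E^{\mathbb P^i}R^i_s\le0.$$
If $k^i<0$, then $R^i_0=b_i$ and the sign is reversed. Since $\psi_n$ is an average of uniform distributions on intervals $[0,s]$, every term of the sum is nonpositive.

Thus $g=0$, so $k^i=0$ for $i\ge1$. As $p\cdot k=0$, we get $k=0$ and $x\in M$. ∎

**Continuity of the paths.** We know that $X_t\in M$ almost surely for each $t$. By closedness and (4.1), almost surely $X_t\in M$ for all $t\ge0$ and $X_{t-}\in M$ for all $t>0$. Since $P$ is continuous, $P_t$ is a supergradient at both points. By (4.3), $X_{t-}=X_t$.

**Proof of Theorem A(1) and A(2).** If $x_m\to x$ in $\operatorname{int}K$, the points $\pi(x_m)$ stay in a compact subset of $M$. Any limit point $y$ satisfies $x-y\in K$ and $W(y)=W(x)$, so $y=\pi(x)$. Hence $\pi$ is continuous.

By (4.3), each $p$ is a supergradient at no more than one point $\Xi(p)\in M$. If $p\in\operatorname{int}K^*$, the function $W(x)-p\cdot x$ attains its maximum at an interior point $x$, by sublinear growth and Lemma 2.1. For any $x$ with $p\in\partial W(x)$, the identity $p\cdot(x-\pi(x))=0$ then forces $x=\pi(x)$. So $\Xi$ is defined on $\operatorname{int}K^*$, and $\Xi(\operatorname{int}K^*)=\mathcal N$.

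Suppose that $p_m\to p\in K^*\setminus\{0\}$ and that each $\Xi(p_m)$ is defined. By (4.1), these points stay in a compact subset of $M$. Every limit point has $p$ as a supergradient. So $\Xi(p)$ is defined and $\Xi(p_m)\to\Xi(p)$. Hence $\Xi$ is continuous on $K^*\setminus\{0\}$, and $M=\overline{\mathcal N}$.

If $M$ avoids the hyperplanes $\{x^i=0\}$, $i\ge1$, then (3.4) shows that $DW$ is a continuous inverse of $\Xi$. Both maps send rays to rays, and the rays of $K^*$ form the cube $\prod_i[a_i,b_i]$. ∎

## 8. Second-order expansions

**Proposition 8.1.** There is a continuous symmetric matrix function $A$ on $M$ such that $\frac12\operatorname{tr}A=\mathcal E$ and
$$B_x(h)=\tfrac12h\cdot A(x)h+o(|h|^2), \tag{8.1}$$
uniformly on compact subsets of $M$. Moreover, for $x_*\in M$ and $\varepsilon>0$, there are $r>0$ and a neighbourhood of $x_*$ in $\operatorname{int}K$ on which
$$\big|B_{x,p}(h)-\tfrac12h\cdot A(x_*)h\big|\le\varepsilon|h|^2\qquad(p\in\partial W(x),\ |h|\le r). \tag{8.2}$$

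*Proof.* First, the hypothesis of Lemma 5.3 now holds for every convergent sequence in $M$. Indeed, let $x_m\to x$ in $M$ and $s_m\to0$. The variables $X^{x_m}_{s_m}$ lie in $M$. In probability, $\Phi(X^{x_m}_{s_m})\to\Phi(x)$ and $x_m-X^{x_m}_{s_m}-L^{x_m}_{s_m}\to0$. So their laws are tight, and every limit law is carried by points $y\in M$ with $x-y\in K$ and $W(y)=W(x)$. The only such point is $x$.

Fix a compact $\mathcal C\subset\operatorname{int}K$. For $x\in M\cap\mathcal C$, write $q_n(h)=\frac12h\cdot A_n(x)h$ with $A_n(x)$ symmetric. These matrices are uniformly bounded. By the preceding paragraph and Lemma 3.2, $\frac12\operatorname{tr}A_n\to\mathcal E$ uniformly on $M\cap\mathcal C$. We claim that
$$\delta_n:=\limsup_{h\to0}\ \sup_{x\in M\cap\mathcal C}\ |h|^{-2}\big|B_x(h)-\tfrac12h\cdot A_n(x)h\big|\to0.$$

Otherwise there are $n_m\to\infty$, $x_m\to x$ and $h_m\to0$ with $|h_m|/r_{n_m}\to0$, along which this quotient stays away from zero. We may assume that $A_{n_m}(x_m)\to A_\infty$, so that $\frac12\operatorname{tr}A_\infty=\mathcal E(x)$. Put $t_m=|h_m|^2$ and
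$$f_m(z)=t_m^{-1}B_{x_m}(\sqrt{t_m}\,z).$$
By (6.1), $f_m(z)\ge\frac12z\cdot A_\infty z-o(1)|z|^2$ on balls whose radii tend to infinity. By Lemma 5.3, the integral of $f_m$ over these balls, against the Gaussian law of $z_{t_m}/\sqrt{t_m}$, is at most $\frac12\operatorname{tr}A_\infty+o(1)$. Hence $f_m\to\frac12z\cdot A_\infty z$ in $L^1_{\rm loc}$.

Each $f_m$ is convex in the coordinates $(e^{\sqrt{t_m}\sigma^i\cdot z}-1)/\sqrt{t_m}$, and these converge smoothly to $\sigma^i\cdot z$. So the convergence is locally uniform. Evaluating at $z=h_m/|h_m|$ gives a contradiction, which proves the claim.

It follows that $|A_n-A_{n'}|\le2(\delta_n+\delta_{n'})$ in operator norm. So $A_n$ converges uniformly to a limit $A$ that satisfies (8.1) and the trace identity. The limit is continuous, because $B_x(h)$ is continuous in $x\in M$ and (8.1) is uniform.

For (8.2), take $\mathcal C$ to be a neighbourhood of $x_*$. Let $y=\pi(x)$ and $k=x-y$. As $x\to x_*$, we have $y\to x_*$ and $k\to0$. The optimal processes from $x$ and $y$ coincide, so their forms $q_n$ differ by at most $C|k||h|^2$. The lower bound in (8.2) follows from (6.1) with $n$ large.

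For the upper bound, put $u=\ell(k\circ e^{\sigma h})$. By (2.5), $|u|\le C|k||h|$, and the vector $x^h-y^h-ue_0$ lies in $K$ and is orthogonal to $p$. Let $F(\delta)=W(y)+p\cdot\delta-W(y+\delta)$, a convex function. For $0<s<1/2$, (8.1) and (5.2) give
$$\begin{aligned}B_{x,p}(h)\le F(y^h-y+ue_0)&\le(1-s)F\Big(\frac{y^h-y}{1-s}\Big)+sF\Big(\frac{ue_0}s\Big)\\&\le\frac{h\cdot A(y)h}{2(1-s)}+o(|h|^2)+\frac{C|k|^2|h|^2}s.\end{aligned}$$
Choose $s$ small, and then choose the neighbourhood and $r$ small. ∎

### Proof of Theorem A(3) and A(4)

The statement on $W_0$ was proved with (3.4). After the initial trade, the optimal portfolio is continuous and stays in $M=\overline{\mathcal N}$. Its consumption is $W_0(X)^{1/(\gamma-1)}$. By $P\cdot dL=0$ and (2.5), it discards nothing, sells stock $i$ only on $\mathcal S_i$ and buys it only on $\mathcal B_i$. So it is a strong solution of the reflected equation. With Lemma 4.2, this proves (4).

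Let $X'$ be any solution, in any filtration in which $w$ is a Brownian motion. For a partition $(s_j)$ of $[0,t]$, put $y_j=(S_{s_{j+1}}/S_{s_j})\circ X'_{s_j}$. As the mesh tends to zero, (8.1) gives, in probability,
$$\sum_j\big[W(y_j)-W(X'_{s_j})\big]\to\int_0^tG(X')\cdot(dw+\vartheta\,ds)-\int_0^t\mathcal E(X')\,ds.$$
By the mean value theorem,
$$W(X'_{s_{j+1}})-W(y_j)=-p_j\cdot\int_{s_j}^{s_{j+1}}\big[(S_{s_{j+1}}/S_s)\circ dL'_s+c'_se_0\,ds\big],$$
where $p_j$ is a supergradient at an intermediate point.

The variation of a continuous function of finite variation does not charge its zero set. So $X'^i_s\ne0$ for $|d\varphi'^i|$-almost every $s$. At these times, (3.4) shows that $p_j^0$ and $p_j^i$ converge to $W_0(X'_s)$ and $W_i(X'_s)$. The reflection conditions and dominated convergence then make the sum of the $dL'$ terms tend to zero. The remaining terms sum to $-\int_0^tW_0(X')c'\,ds$ in the limit. Altogether,
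$$dW(X')=G(X')\cdot dw+\big(\beta W(X')-U(c')\big)dt.$$
Thus $J'$ is a local martingale, and Lemma 4.2 gives $X'=X$. ∎

### Proof of Theorem B

Fix $\bar x\in\operatorname{int}K\setminus\Sigma$. Put $x_*=\pi(\bar x)$ and $k=\bar x-x_*$. Let
$$\mathcal I=\{0\le i\le d:\ x_*^i\ne0\},\qquad E=\operatorname{span}\{e_i:i\in\mathcal I\},\qquad\mathcal T=\{i\ge1:\ k^i\ne0\}.$$

**Expansion along $E$ near $x_*$.** For $x$ near $x_*$ and small $\delta\in E$, we write $x+\delta=s\,x^h$ as follows. Take $s=1+\delta^0/x^0$ if $0\in\mathcal I$, and $s=1$ otherwise. Define $h$ by requiring $se^{\sigma^i\cdot h}$ to equal $1+\delta^i/x^i$ for stocks in $\mathcal I$, and $1$ for the other stocks.

Now use the scaling of $W$, the estimate (8.2) and the identity
$$W(x^h)=W(x)+\sum_ix^ip^i(e^{\sigma^i\cdot h}-1)-B_{x,p}(h).$$
By (3.4), the numbers $x^ip^i$ converge as $x\to x_*$. We obtain a quadratic form $Q$ on $E$ with the following property. For every $\varepsilon>0$ there are $r>0$ and a neighbourhood of $x_*$ on which
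$$|W(x+\delta)-W(x)-p\cdot\delta-Q(\delta)|\le\varepsilon|\delta|^2\qquad(p\in\partial W(x),\ \delta\in E,\ |\delta|\le r). \tag{8.3}$$

**Transfer to $\bar x$.** Choose $t\in(0,1)$ so small that $x_*+tk$ lies in this neighbourhood. For $x$ near $\bar x$, continuity of $\pi$ and (2.5) give $x-\pi(x)-(1-t)k\in K$. Hence
$$W(x)=W(\pi(x))\le W(x-(1-t)k)\le W(x).$$
So near $\bar x$, the function $W$ is a translate of $W$ near $x_*+tk$. Therefore (8.3) also holds near $\bar x$.

**The remaining directions.** For $i\in\mathcal T$, let $f_i=e_i-a_ie_0$ if $k^i>0$, and $f_i=e_i-b_ie_0$ if $k^i<0$. For $x$ near $\bar x$, the $i$th coordinate of $x-\pi(x)$ has the sign of $k^i$. By (2.5), every supergradient at $x$ is orthogonal to $f_i$. Thus $W$ is constant along $f_i$ near $\bar x$.

The space $E$ and the vectors $f_i$ span $\mathbb R^{d+1}$. Indeed, each stock outside $\mathcal I$ belongs to $\mathcal T$, because $\bar x^i\ne0$. So it suffices to obtain $e_0$, which we do if $0\in\mathcal I$ or $\mathcal I\cap\mathcal T\ne\emptyset$. If both conditions failed, then $\ell_{\mathcal T}(\bar x)=x_*^0=0$, contrary to $\bar x\notin\Sigma$.

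Compose $Q$ with a projection onto $E$ whose kernel lies in the span of the $f_i$. Then (8.3) holds near $\bar x$ for all small $\delta\in\mathbb R^{d+1}$, with a form $Q$ that does not depend on $\varepsilon$.

**Conclusion.** It follows that $W$ is differentiable near $\bar x$. For every $\varepsilon$, the gradient of $W-Q$ is $C\varepsilon$-Lipschitz in some neighbourhood of $\bar x$. So $DW$ is strictly differentiable at every point of the open set $\operatorname{int}K\setminus\Sigma$, and $W$ is $C^2$ there.

The gradient inequalities express $DW\in K^*$. The inequality $\mathcal LW-\beta W+U^*(W_0)\le0$ follows from (2.2) and Itô's formula, using constant consumption and no trading for a short time. If no gradient constraint binds, then $x\in\mathcal N\subset M$. There the identity $\frac12\operatorname{tr}A=\mathcal E$ is exactly $\mathcal LW-\beta W+U^*(W_0)=0$. ∎
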